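\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{im}}

\title[A uniform bijection between clusters and Catalan regions]{A uniform bijection between facets of the generalized cluster complex and regions of the extended Catalan arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
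For every finite crystallographic root system $\Phi$ and every $m\ge1$, we construct a bijection from the facets of the generalized cluster complex $\Delta^m(\Phi)$ to the dominant regions of the $m$-Catalan arrangement. It takes negative simple roots to simple separating walls and preserves parabolic type. The construction and its proof are the same in all types, which answers a question of Fishel, Kallipoliti and Tzanaki. We realize the regions and the noncrossing partitions as solutions of two polynomial systems of degree $mh+1$, and join these by analytic continuation along a prescribed path. One of the two systems also yields the intermediate parking space conjecture for all irreducible real reflection groups.
\end{abstract}

\maketitle

\section{Introduction}

The cluster complex of a finite root system $\Phi$ \cite{FZ} was extended by Fomin and Reading \cite{FR} to a family of complexes $\Delta^m(\Phi)$, $m\ge1$. The vertices of $\Delta^m(\Phi)$ are the negative simple roots and $m$ colored copies of each positive root. We write $\cD^m(\Phi)$ for its set of facets.

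When $\Phi$ is crystallographic, it also has an $m$-Catalan arrangement $\Cat^m(\Phi)$, formed by the hyperplanes $H_{\alpha,k}=\{x\mid\langle\alpha,x\rangle=k\}$ with $\alpha\in\Phi_{>0}$ and $0\le k\le m$. We write $\cR^m(\Phi)$ for the set of its regions in the dominant chamber. A wall of a region is \emph{separating} if it separates the region from the origin. If $\Phi$ is irreducible, with rank $n$, Coxeter number $h$ and exponents $e_i$, then \cite{Ath04,FR}
\[
\#\cD^m(\Phi)=\#\cR^m(\Phi)=\prod_{i=1}^n\frac{mh+e_i+1}{e_i+1}.
\]

Fishel, Kallipoliti and Tzanaki \cite{FKT} explained this equality in type $A_n$ by a bijection under which negative simple roots correspond to simple separating walls. They asked for a uniform bijection with the same property. Related bijections in type $C$ appear in \cite{KT}. Facets are uniformly in bijection with generalized noncrossing partitions \cite{BRT,STW}, so the difficulty is to pass from noncrossing partitions to regions. For $m=1$ there are type-preserving bijections in the classical types \cite{FI,Kim}, and Armstrong, Stump and Thomas \cite{AST} gave a bijection in all types which is characterized uniformly but established case by case. The enumerative side is better understood: see \cite{Thi} for the count by simple separating walls, and \cite{GLTW,DJV} for uniform counts of noncrossing partitions, the latter refined by parabolic type. We know of no earlier bijection with a uniform proof, even for $m=1$, and of no earlier uniform construction for $m\ge2$.

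In this paper we give one for all $\Phi$ and $m$. Let $W$ be the Weyl group. For a dominant region $R$, let $W(R)$ be generated by the reflections $s_\alpha$ for which $H_{\alpha,m}$ is a non-separating wall of $R$. A facet $D$ likewise determines a subgroup $W(D)$, through its root configuration (Section~\ref{ss:cl}). We call the conjugacy class of either subgroup the \emph{type}.

\begin{theorem}\label{main}
Let $\Phi$ be a finite crystallographic root system with simple roots $\alpha_1,\dots,\alpha_n$, and let $m\ge1$. There is a uniformly defined bijection $\omega:\cD^m(\Phi)\to\cR^m(\Phi)$ such that, for every facet $D$,
\begin{enumerate}
\item $-\alpha_i\in D$ if and only if $H_{\alpha_i,m}$ is a separating wall of $\omega(D)$;
\item $D$ and $\omega(D)$ have the same type.
\end{enumerate}
\end{theorem}

In particular, $\omega$ matches the facets of the positive part of $\Delta^m(\Phi)$ with the bounded dominant regions. In type $A_n$, property (1) is the main theorem of \cite{FKT}.

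As in \cite{FKT}, the bijection is a composite of two maps. Our intermediate set is the set $\cN^m(\Phi)$ of generalized noncrossing partitions. Its elements have a type and a support (Section~\ref{ss:nc}).

\begin{theorem}\label{regions}
There is a uniformly defined, type-preserving bijection $\varphi:\cR^m(\Phi)\to\cN^m(\Phi)$ such that $H_{\alpha_i,m}$ is a separating wall of $R$ if and only if $i\notin\supp\varphi(R)$.
\end{theorem}

\begin{theorem}\label{facets}
The type-preserving bijection $\psi:\cD^m(\Phi)\to\cN^m(\Phi)$ of \cite{STW} has the property that $-\alpha_i\in D$ if and only if $i\notin\supp\psi(D)$.
\end{theorem}

Theorem~\ref{facets} is essentially due to Stump, Thomas and Williams. The new result is Theorem~\ref{regions}. To prove it, we show that noncrossing partitions label the orbits of zeros of the vector field $E+E^{m+1}$, where $E$ is the Euler field of the Frobenius manifold $V/W$. Regions label the critical points of a convex function on the flats of the Shi arrangement. Both problems are systems of $n$ equations of degree $mh+1$, and we join them by an explicit one-parameter family.

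The construction involves no choices beyond the Coxeter element, and it does not assume that the two sets are equinumerous. It is, however, analytic: we do not obtain a combinatorial rule. Our arguments do not use the classification of root systems. Of the results we quote, Yoshinaga's theorem involves a check in rank two, and Bessis's theorem uses the number of reduced reflection factorizations of a Coxeter element, which is computed without cases in \cite{Mic,CD}.

Several of the ideas have precedents. Labeling regions by critical points, and writing the critical equations with logarithmic vector fields, go back to \cite{Var,OT}. Gordon and Ripoll rephrased the parking space conjecture in Bessis's framework, as reported in \cite{Dou}. Douvropoulos \cite{Dou} has also advocated the differential geometry of $V/W$ and free multiarrangements as tools for these questions.

The paper is organized as follows. Section~\ref{s:pre} fixes notation, and Section~\ref{s:shi} describes regions by their non-separating walls. Section~\ref{s:zeros} treats the field $E+E^{m+1}$. Theorems~\ref{regions} and~\ref{facets} are proved in Sections~\ref{s:reg} and~\ref{s:fac}. Section~\ref{s:con} contains the proof of Theorem~\ref{main}, the application to parking spaces and an open question.

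\section{Preliminaries}\label{s:pre}

\subsection{Root systems}
Let $V$ be the complexification of the Euclidean space spanned by $\Phi$, with the inner product extended bilinearly. We write $\alpha(x)=\langle\alpha,x\rangle$, and use the same symbol for a real affine subspace and its complexification. The simple reflections are numbered so that $c=s_1\cdots s_n$ is a bipartite Coxeter element. For $K\subseteq[n]=\{1,\dots,n\}$, the standard parabolic subsystem, its Weyl group and the corresponding subword of $c$ are $\Phi_K$, $W_K$ and $c_K$. The stabilizer of $x\in V$ is $W_x$. For a set $A$ of roots, $W_A$ is generated by the $s_\alpha$ with $\alpha\in A$.

For reducible $\Phi$, all our sets are products over the irreducible components. For irreducible $\Phi$, we put
\[p=mh+1\]
and let the long roots have squared length $2$. The eigenvalue $\exp(2\pi\ii/h)$ of $c$ is simple, and its eigenvectors lie on no reflecting hyperplane. Let $v$ be the eigenvector on which the highest root takes the value $1$.

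\subsection{Noncrossing partitions}\label{ss:nc}
The reflection length of $w\in W$ is $\ell(w)=\operatorname{codim}V^w$. A product is \emph{reduced} if the lengths of its factors add up to its length, and $u\le w$ means that $u\cdot(u^{-1}w)$ is reduced. The set $\cN^m(\Phi)$ consists of the multichains $\nu=(\nu_1\le\dots\le\nu_m\le c)$ \cite{Arm}. We identify $\nu$ with the reduced factorization $c=w_0w_1\cdots w_m$ given by $\nu_j=w_0\cdots w_{j-1}$.

Let $W(\nu)$ be the pointwise stabilizer of $V^{\nu_1}$. Its conjugacy class is the \emph{type} of $\nu$. The \emph{support} $\supp\nu$ is the least $K$ with $\nu_m\in W_K$. An element below $c$ lies in $W_K$ exactly when it is below $c_K$ \cite{BW}. Hence
\begin{equation}\label{ncK}
\cN^m(\Phi_K)=\{\nu\in\cN^m(\Phi)\mid\supp\nu\subseteq K\}.
\end{equation}

\subsection{Cluster complexes and subwords}\label{ss:cl}
We use the model of \cite[Chapter 5]{STW}. For irreducible $\Phi$, let $(r_1,r_2,\dots)$ be the word formed by the first $n+m|\Phi_{>0}|$ letters of $s_1\cdots s_ns_1\cdots s_n\cdots$. The vertices of $\Delta^m(\Phi)$ can be identified with the positions in this word, with $-\alpha_i$ at position $i$. The facets are then the $n$-sets $D$ whose complement spells $w_\circ^m$ in the positive Artin monoid, $w_\circ$ being the longest element.

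For $j\in D$, let $u_j$ be the word formed by the letters before position $j$ and outside $D$. Put $\tau_j=u_jr_ju_j^{-1}\in W$. The \emph{color} of $\tau_j$ is the number of times the gallery $u_j$ crosses the reflecting hyperplane of $\tau_j$. Let $\delta_k$ be the product of the $\tau_j$ of color $k$, taken in the reflection order of the $c$-sorting word of $w_\circ$.

\begin{theorem}[{\cite[Theorem 5.7.2]{STW}}]\label{stw}
The map $D\mapsto(\delta_0,\dots,\delta_m)$ is a bijection from $\cD^m(\Phi)$ to the reduced factorizations $c=\delta_0\cdots\delta_m$.
\end{theorem}

We set $\psi(D)=(\delta_m\le\delta_{m-1}\delta_m\le\dots\le\delta_1\cdots\delta_m)$. The group $W(D)$ is the smallest parabolic subgroup containing the reflections of color $m$, so that $W(D)=W(\psi(D))$.

\section{Shi tableaux and ceilings}\label{s:shi}

The \emph{Shi tableau} of a dominant region $R$ consists of the integers $k_\alpha=\min\{m,\lfloor\alpha(x)\rfloor\}$, $\alpha\in\Phi_{>0}$, where $x\in R$. The following is a restatement of \cite[Theorem 3.6]{Ath05}.

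\begin{theorem}\label{tab}
Integers $0\le k_\alpha\le m$ form the Shi tableau of a dominant region if and only if
\begin{equation}\label{shi}
\min\{m,k_\alpha+k_\beta\}\le k_{\alpha+\beta}\le k_\alpha+k_\beta+1
\quad\text{whenever }\alpha,\beta,\alpha+\beta\in\Phi_{>0}.
\end{equation}
\end{theorem}

Put $\supp R=\{i\mid k_{\alpha_i}<m\}$. Let $A(R)$ be the set of $\alpha$ for which $H_{\alpha,m}$ is a non-separating wall, or \emph{ceiling}, of $R$. Thus $W(R)=W_{A(R)}$.

\begin{lemma}\label{supp}
The hyperplane $H_{\alpha_i,m}$ is a separating wall of $R$ if and only if $i\notin\supp R$. Restriction of tableaux identifies $\{R\mid\supp R\subseteq K\}$ with $\cR^m(\Phi_K)$, and it preserves $A(R)$.
\end{lemma}

\begin{proof}
The hyperplane $H_{\alpha,m}$ is a wall exactly when switching $k_\alpha$ between $m-1$ and $m$ gives another tableau. Lowering $k_{\alpha_i}$ from $m$ to $m-1$ preserves \eqref{shi}, because $\alpha_i$ is not a sum of two positive roots. If $\supp R\subseteq K$, then $k_\alpha=m$ for all $\alpha\notin\Phi_K$. Conversely, a tableau for $\Phi_K$ extended by the value $m$ satisfies \eqref{shi}. The claim about $A(R)$ follows from the description of walls.
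\end{proof}

Now let $\Phi$ be irreducible, and consider the arrangements
\[
\cB=\{H_{\alpha,k}\mid\alpha\in\Phi_{>0},\ |k|<m\},\qquad
\cS=\cB\cup\{H_{\alpha,m}\mid\alpha\in\Phi_{>0}\}.
\]
The first is $W$-stable. The second is the extended Shi arrangement, which has $p^n$ regions \cite{Yos}. For $A\subseteq\Phi_{>0}$, put $L_A=\bigcap_{\alpha\in A}H_{\alpha,m}$. A \emph{pair} $(C,A)$ consists of a region $C$ of $\cB$ and a set $A\subseteq\Phi_{>0}$ with $C\cap L_A\ne\emptyset$. We call it \emph{dominant} if $C$ is dominant.

\begin{lemma}\label{pairs}
\begin{enumerate}
\item If $(C,A)$ is a pair, then $A$ is linearly independent.
\item There are $p^n$ pairs.
\item Let $C(R)$ be the region of $\cB$ containing $R$. Then $R\mapsto(C(R),A(R))$ is a bijection from $\cR^m(\Phi)$ to the dominant pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For distinct $\alpha,\beta\in A$, the difference $\alpha-\beta$ vanishes at a point of $C$. So it is not a root, and $\langle\alpha,\beta\rangle\le0$. Positive roots with pairwise nonpositive inner products are independent.

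(2) By (1) and deletion--restriction, the hyperplanes $H_{\alpha,m}$ cut the open convex set $C$ into as many pieces as there are pairs $(C,A)$. These pieces are the regions of $\cS$.

(3) Fix a dominant $C$. Let $\mathcal P$ be the set of $\alpha$ for which $H_{\alpha,m}$ meets $C$, with the root order. A region $R\subseteq C$ is determined by the order ideal $\{\alpha\in\mathcal P\mid k_\alpha=m-1\}$. We claim that every order ideal $I$ of $\mathcal P$ occurs.

Put $k_\alpha=m-1$ on $I$ and $k_\alpha=m$ on $\mathcal P\setminus I$. Outside $\mathcal P$, use the value common to all regions in $C$. Let $\gamma=\alpha+\beta$, and choose a region $R'\subseteq C$ with the prescribed entry $k_\gamma$. The upper bound in \eqref{shi} is trivial if $k_\alpha$ or $k_\beta$ is at least $m-1$. Otherwise all three entries agree with those of $R'$, and the bound holds.

The lower bound is trivial if $k_\gamma=m$, so let $k_\gamma<m$. Then $\alpha,\beta,\gamma<m$ on $R'$. If $k_\alpha=m$, then $\alpha$, and hence $\gamma$, exceeds $m$ somewhere on $C$. This gives $\gamma\in I$ and $\alpha\in\mathcal P\setminus I$, which is impossible. So $k_\alpha<m$, and likewise $k_\beta<m$. Again the three entries agree with those of $R'$, and the claim follows.

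Consequently $A(R)$ is the set of maximal elements of the ideal of $R$, and $R\mapsto A(R)$ is a bijection from the regions in $C$ to the antichains of $\mathcal P$. If $(C,A)$ is a pair, then $A$ is such an antichain. By the count in (2), every antichain arises in this way.
\end{proof}

\section{From zeros of a vector field to partitions in $\cN^m(\Phi)$}\label{s:zeros}

In this section $W$ may be any irreducible finite real reflection group. In the noncrystallographic case, $v$ is any eigenvector of $c$ for $\exp(2\pi\ii/h)$.

Basic invariants $f_1,\dots,f_n$ of degrees $d_1\le\dots\le d_{n-1}<d_n=h$ give the quotient map $f:V\to M=V/W\cong\CC^n$. We scale $f_n$ so that $f(v)=(0,\dots,0,-1)$. Put
\[
e=\frac{\partial}{\partial f_n},\qquad E=\sum_i\frac{d_i}{h}f_i\frac{\partial}{\partial f_i}.
\]
These fields do not depend on the remaining choices. We need the following properties of the canonical Frobenius structure on $M$ with unit $e$.

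\begin{theorem}[Saito \cite{Sai}, Dubrovin \cite{Dub}]\label{frob}
The tangent spaces of $M$ carry a commutative associative product $\circ$ with unit $e$, which is homogeneous in the sense that $\operatorname{Lie}_E(\circ)=\circ$. For suitable basic invariants (flat coordinates):
\begin{enumerate}
\item the structure constants are polynomials in $f_1,\dots,f_{n-1}$;
\item the matrix $U$ of multiplication by $E$ is the Gram matrix $(\langle df_i,df_j\rangle)$ times a constant invertible matrix.
\end{enumerate}
\end{theorem}

We use these coordinates, and powers of $E$ refer to $\circ$. By (1), $U_{y-ze}=U_y-z$ for $y\in M$ and $z\in\CC$. By (2), $\det U=0$ defines the discriminant of $f$. So the line $z\mapsto y-ze$ meets the discriminant exactly at the eigenvalues of $U_y$.

Let $\Omega\subset M$ be the set where all eigenvalues of $U$ have negative real part. It is a bundle of half-planes over $\CC^{n-1}$, hence contractible. It avoids the discriminant and contains $f(v)$. Let $\widetilde\Omega$ be the sheet of $f^{-1}(\Omega)$ containing $v$.

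Put $P(z)=z+z^{m+1}$. Its set of roots $\Sigma$ consists of $z_0=0$ and $z_j=\exp(-(2j-1)\pi\ii/m)$ for $1\le j\le m$. Let $\rho_0$ be the segment from $2$ to $0$. For $j\ge1$, let $\rho_j$ go from $2$ clockwise along $|z|=2$ to $2z_j$, and then straight to $z_j$. Let $\gamma_j$ be the loop that follows $\rho_j$, encircles $z_j$ counterclockwise and returns. Then $\gamma_0\gamma_1\cdots\gamma_m$, read from left to right, is homotopic to the counterclockwise circle $|z|=2$.

Let $M_\Sigma$ be the set of $y$ such that all eigenvalues of $U_y$ lie in $\Sigma$. For $y\in M_\Sigma$, transfer these paths to $M$ by $z\mapsto y-ze$, and lift them to $V$ starting in $\widetilde\Omega$. The lift of $\gamma_j$ ends in $w_j\widetilde\Omega$ for a unique $w_j\in W$. The lift of $\rho_0$ ends at a point $x_y\in f^{-1}(y)$.

\begin{theorem}[Bessis \cite{Bes}]\label{bessis}
The map $y\mapsto\nu(y)=(w_0,\dots,w_m)$ is a bijection from $M_\Sigma$ to the reduced factorizations $c=w_0\cdots w_m$, that is, to $\cN^m(\Phi)$. Moreover, $\ell(w_j)$ equals both the algebraic multiplicity of $z_j$ as an eigenvalue of $U_y$ and the rank of the stabilizer of a point over $y-z_je$.
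\end{theorem}

This is the trivialization theorem for the Lyashko--Looijenga map; see properties (P1)--(P3) in \cite[Section 2.2]{Rip}. It is stated there for centered configurations and one particular system of loops. Translation along $e$ removes the centering, and a change of loops acts on the factorizations by Hurwitz moves.

The element $w_0$ is the monodromy of a small loop around $y$, so it fixes $x_y$. Comparing ranks gives
\begin{equation}\label{stab}
W_{x_y}=W(\nu(y)).
\end{equation}

We next describe $U$ locally. Let $x\in V$ and $y=f(x)$. Write $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $V_0$ is the fixed space of the reflection group $W_x$ and the other summands are irreducible. Choose homogeneous basic invariants $q_1,\dots,q_n$ of $W_x$, each depending on one summand. Those on $V_0$ are orthonormal linear coordinates, and the others have degree at least $2$. Centered at $x$, the $q_i$ are local holomorphic coordinates on $M$ at $y$.

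\begin{lemma}\label{local}
The image of $U_y$ is spanned by the $\partial/\partial q_i$ with $\deg q_i=1$. The field $Z=\sum_i\deg(q_i)\,q_i\,\partial/\partial q_i$ equals $UY$ for some germ $Y$ of a holomorphic vector field at $y$.
\end{lemma}

\begin{proof}
By Theorem~\ref{frob}(2), the image of $U$ on germs is generated by the push-forwards to $M$ of the gradients of the coordinates $q_i$. At $x$, the product $\langle dq_i,dq_j\rangle$ is $1$ if $q_i=q_j$ is linear, and $0$ otherwise. The field $Z$ is the push-forward of the gradient of the $W_x$-invariant function $x'\mapsto\frac12\langle x'-x,x'-x\rangle$.
\end{proof}

By Theorem~\ref{frob}(2), $E^{m+1}=UE^m$ is a polynomial combination of gradients. So $-hE^{m+1}$ lifts to a $W$-equivariant polynomial vector field $\Theta^\circ:V\to V$. Since $[E,E^{m+1}]=mE^{m+1}$, this lift is homogeneous of degree $p$. The field $hP(E)$ therefore lifts to
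\[
\Theta(x)=x-\Theta^\circ(x).
\]

Call a system of $n$ polynomials of degree at most $p$ on $V$ \emph{regular} if its parts of degree $p$ have no common zero but the origin, and its Jacobian is invertible at every zero of the system. By B\'ezout's theorem, a regular system has exactly $p^n$ zeros.

\begin{theorem}\label{zeros}
The system $\Theta$ is regular, and its zero set is $\cZ=f^{-1}(M_\Sigma)$.
\end{theorem}

\begin{proof}
Let $y\in M_\Sigma$. By Lemma~\ref{local}, the corank of $U_y-z_j$ is the rank of the stabilizer of a point over $y-z_je$. By Theorem~\ref{bessis}, this is the algebraic multiplicity of $z_j$. So $U_y$ is diagonalizable.

The operator $P(U)$ is multiplication by $P(E)$, and $P(E)=P(U)e$. Hence $P(E)$ vanishes at a point $y$ if and only if $P(U_y)=0$, that is, if and only if $y\in M_\Sigma$. By equivariance $\Theta(x)\in V_0$, and $df_x$ is injective on $V_0$. So $\cZ=f^{-1}(M_\Sigma)$. If $\Theta^\circ(x)=0$ and $y=f(x)$, then $U_y$ is nilpotent, so $y\in M_\Sigma$ and $U_y=0$. Then $E$ vanishes at $y$, and $x=0$.

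We now show that the zeros of $P(E)$ on $M$ are simple. Let $y\in M_\Sigma$, and let $\delta$ be a tangent vector at $y$ with $\partial_\delta P(E)=0$. The entries of $P(U)$ are polynomial combinations of the components of $P(E)$, which vanish at $y$. So $\partial_\delta P(U)=0$.

Fix $z\in\Sigma$ and write $P(T)=P_1(T)(T-z)$. Apply Lemma~\ref{local} at $y-ze$ and translate back to $y$. This gives a germ $Z=(U-z)Y$ vanishing at $y$. Differentiating $P(U)Y=P_1(U)Z$ along $\delta$ yields $P_1(U_y)\,\partial_\delta Z=0$. Thus
\[
\partial_\delta Z\in\ker P_1(U_y)=\im(U_y-z).
\]
In the coordinates $q_i$, the map $\delta\mapsto\partial_\delta Z$ is diagonal and invertible, and $\im(U_y-z)$ is a coordinate subspace. Hence $\delta\in\im(U_y-z)$. This holds for all $z\in\Sigma$, and $U_y$ is diagonalizable with eigenvalues in $\Sigma$. Therefore $\delta=0$.

Finally, let $x\in\cZ$ and let $\Lambda$ be the derivative of $\Theta$ at $x$. It commutes with $W_x$, so it preserves $V_0$ and acts by a scalar $\mu_j$ on each $V_j$ with $j\ge1$. If $q_i$ depends on such a $V_j$, the derivative of $q_i$ along $\Theta$ is $\deg(q_i)\mu_jq_i$ plus invariants of higher degree. So, with the $q_i$ ordered by degree, the linear part of $hP(E)$ at $f(x)$ is block triangular. Its diagonal blocks are $\Lambda|_{V_0}$ and the scalars $\deg(q_i)\mu_j$. We have just shown that it is invertible, so $\Lambda$ is invertible too.
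\end{proof}

\section{From dominant regions to partitions in $\cN^m(\Phi)$}\label{s:reg}

Until Section~\ref{ss:supp}, the root system $\Phi$ is irreducible and crystallographic.

\subsection{Equations for the regions}
Let $B$ be the space of polynomial vector fields on $V$ of degree at most $mh$ that are tangent to all hyperplanes of $\cS$. Write $\bar\theta$ for the homogeneous part of degree $mh$ of $\theta\in B$. The following combines Yoshinaga's freeness theorem \cite{Yos} with the structure of Coxeter multiderivations \cite{Ter}; see \cite[Section 1 and Proposition 3.1]{AT}.

\begin{theorem}\label{free}
The space $B$ has dimension $n$, and the determinant of a basis is a nonzero constant times the defining polynomial $Q_\cS$ of $\cS$. The map $\theta\mapsto\bar\theta$ is injective, and its image is a $W$-module isomorphic to $V$.
\end{theorem}

So there is a linear isomorphism $V\to B$, $u\mapsto\theta_u$, with $\bar\theta_{wu}=w\bar\theta_u$, and it is unique up to a scalar. The vector $\bar\theta_v(v)$ is nonzero, because the leading form of $Q_\cS$ does not vanish at $v$. Equivariance under $c$ shows that it is a multiple of $v$. We fix the scalar by requiring $\bar\theta_v(v)=v$.

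For $a\in\CC$, define operators on functions and on vector fields by
\begin{equation}\label{DL}
\sigma_i^a=s_i+a\,\frac{1-s_i}{\alpha_i}=\frac{\alpha_i-a}{\alpha_i}\,s_i+\frac a{\alpha_i}.
\end{equation}
On $\CC[V]$ they satisfy the Coxeter relations, since they come from the polynomial representation of the graded affine Hecke algebra \cite{Lus}. They define an action $w\mapsto\sigma_w^a$ of $W$ that is polynomial in $a$ and does not raise degrees. The next lemma reformulates \cite[Theorem 3.5]{AT}.

\begin{lemma}\label{hecke}
We have $\sigma_i^m\theta_u=\theta_{s_iu}$.
\end{lemma}

\begin{proof}
Let $\theta\in B$. As $\theta$ is tangent to $H_{\alpha_i,0}$, the field $\theta-s_i\theta$ vanishes there. Its quotient by $\alpha_i$ is polynomial and $s_i$-invariant, hence tangent to $H_{\alpha_i,0}$. So $\sigma_i^m\theta$ is polynomial, is tangent to $H_{\alpha_i,0}$ and has leading part $s_i\bar\theta$. Since $s_i$ permutes $\cS\setminus\{H_{\alpha_i,m}\}$, the second expression in \eqref{DL} shows tangency to the other hyperplanes of $\cS$. Thus $\sigma_i^m\theta\in B$, and elements of $B$ are determined by their leading parts.
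\end{proof}

On the real complement of $\cB$, consider the $W$-invariant function
\[
\Psi(x)=\tfrac12\langle x,x\rangle-\sum_{\alpha\in\Phi_{>0}}\sum_{|k|<m}\log|\alpha(x)-k|.
\]
Its differential is a rational $1$-form on $V$. For $u\in V$, put
\[
F^0_u=d\Psi(\theta_u),\qquad F^1_u=\langle u,\Theta\rangle.
\]
These are polynomials of degree at most $p$, linear in $u$. Lemma~\ref{hecke} and the invariance of $\Psi$ give $\sigma_w^mF^0_u=F^0_{wu}$, while $\sigma_w^0F^1_u=F^1_{wu}$. We join the two systems by
\begin{equation}\label{family}
F^t_u=\frac1{|W|}\sum_{w\in W}\sigma_w^{(1-t)m}\bigl((1-t)F^0_{w^{-1}u}+tF^1_{w^{-1}u}\bigr),\qquad t\in\CC.
\end{equation}
At $t=0$ and $t=1$ this returns $F^0$ and $F^1$. For all $t$, it satisfies
\begin{equation}\label{equiv}
\sigma_w^{(1-t)m}F^t_u=F^t_{wu}.
\end{equation}

By elimination theory, regularity is a Zariski open condition, and $F^1$ is regular by Theorem~\ref{zeros}. So $F^t$ is regular for all $t$ outside a finite set $T$, and $1\notin T$. The zeros of $F^t$ form a covering of $\CC\setminus T$ with $p^n$ sheets. The set $T$ may contain $0$.

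\begin{proposition}\label{branches}
To each pair $(C,A)$ one can canonically attach a holomorphic germ $x_{C,A}(t)\in V$ at $t=0$ such that:
\begin{enumerate}
\item $x_{C,A}(t)$ is a zero of $F^t$, and $\alpha(x_{C,A}(t))=(1-t)m$ for $\alpha\in A$;
\item $x_{wC,wA}(t)=w\,x_{C,A}(t)$ whenever $wA\subseteq\Phi_{>0}$;
\item for small $t\ne0$, distinct pairs give distinct points.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $G^t_u(x)=F^t_u((1-t)x)$. By \eqref{equiv}, $\sigma_i^mG^t_u=G^t_{s_iu}$. Define a rational $1$-form $\xi_t$ on $V$ by $\xi_t(\theta_u)=G^t_u$. Then $\xi_0=d\Psi$, and $Q_\cS\xi_t$ is polynomial in $(x,t)$ by Theorem~\ref{free}. Solving \eqref{DL} for $s_i$ gives
\[
s_i\theta_u=\frac{\alpha_i\theta_{s_iu}-m\theta_u}{\alpha_i-m},\qquad
s_iG^t_u=\frac{\alpha_iG^t_{s_iu}-mG^t_u}{\alpha_i-m}.
\]
So $\xi_t(s_i\theta_u)=s_i(\xi_t(\theta_u))$, which means that $\xi_t$ is $W$-invariant. It has no pole along $H_{\alpha,-m}$, since this hyperplane is not in $\cS$. By invariance it has none along $H_{\alpha,m}$. Thus $\xi_t$ is holomorphic in $(x,t)$ away from the hyperplanes of $\cB$.

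On $C\cap L_A$, the function $\Psi$ has positive definite Hessian and tends to $+\infty$ at the boundary and at infinity. So it has a unique critical point there, which is nondegenerate. By the implicit function theorem, this point extends uniquely to a holomorphic germ $y_{C,A}(t)\in L_A$ at which the restriction of $\xi_t$ to $L_A$ vanishes. Put
\[x_{C,A}(t)=(1-t)\,y_{C,A}(t).\]
Every $\theta_u$ is tangent to $L_A$, so $G^t$ vanishes at $y_{C,A}(t)$. This proves (1). Uniqueness and the invariance of $\xi_t$ give (2).

For (3), take $t\notin T$ small. Put $y=y_{C,A}(t)$ and $A'=\{\alpha\in\Phi_{>0}\mid\alpha(y)=m\}$. The real part of $y$ lies in $C$, so $y$ determines $C$, and $A'$ is independent by Lemma~\ref{pairs}. It suffices to show that $A'=A$.

Suppose that $\beta\in A'\setminus A$. Choose affine coordinates $\zeta_1,\dots,\zeta_n$ centered at $y$, of which the first $k$ are the functions $\alpha-m$ with $\alpha\in A'$, and $\zeta_1=\beta-m$. Write $\xi_t=\sum g_i\,d\zeta_i$. By the tangency of $\theta_u$, each $G^t_u$ lies in the ideal generated by
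\[
\zeta_1g_1,\ \dots,\ \zeta_kg_k,\ g_{k+1},\ \dots,\ g_n.
\]
The directions $\partial/\partial\zeta_i$ with $i=1$ or $i>k$ are tangent to $L_A$, so the corresponding $g_i$ vanish at $y$. Hence all $n$ generators vanish at $y$, and the first vanishes to order at least two. The Jacobian of $G^t$ at $y$ is then singular, contrary to $t\notin T$.
\end{proof}

\subsection{The continuation}
Consider the arc
\[
t(s)=s+\ii\,\varepsilon\,s(1-s),\qquad 0<s\le1.
\]
Since $T$ is finite, for all small $\varepsilon>0$ these arcs avoid $T$ and no point of $T$ lies between two of them. They therefore define the same analytic continuation. Let $x_{C,A}\in\cZ$ be the value at $t=1$ of the continued germ $x_{C,A}(t)$.

For $R\in\cR^m(\Phi)$, put
\[
x_R=x_{C(R),A(R)},\qquad \chi(R)=\nu(f(x_R)).
\]

\begin{theorem}\label{chi}
The stabilizer of $x_R$ is $W(R)$, and $\chi:\cR^m(\Phi)\to\cN^m(\Phi)$ is a type-preserving bijection.
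\end{theorem}

\begin{proof}
By Lemma~\ref{pairs}(2) and Proposition~\ref{branches}, the germs give all $p^n$ sheets of the covering. So $(C,A)\mapsto x_{C,A}$ is a bijection from the pairs to $\cZ$. The identities in Proposition~\ref{branches}(1) and (2) persist under continuation. At $t=1$, they say that $W_A$ fixes $x_{C,A}$, and that $x_{wC,wA}=w\,x_{C,A}$ whenever $wA\subseteq\Phi_{>0}$.

Any pair $(C',A')$ can be written as $(wC,wA)$ with $C$ dominant. The roots in $A=w^{-1}A'$ take the value $m$ at a point of $C$, so they are positive and $(C,A)$ is a pair. Hence every $W$-orbit in $\cZ$ contains the point of a dominant pair.

Now let $(C,A)$ and $(C',A')$ be dominant pairs with $x_{C',A'}=w\,x_{C,A}$. Let $w'$ have minimal Coxeter length in $wW_A$. Then $w'A\subseteq\Phi_{>0}$, so
\[
x_{C',A'}=w'x_{C,A}=x_{w'C,w'A}.
\]
Thus $(C',A')=(w'C,w'A)$. As $C$ and $C'$ are both dominant, $w'=1$. So the two pairs coincide, and $w\in W_A$.

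Therefore the dominant pairs give one point in each orbit, and the stabilizer of $x_{C,A}$ is $W_A$. By Lemma~\ref{pairs}(3) and Theorems~\ref{zeros} and~\ref{bessis}, the map $\chi$ is a bijection. By \eqref{stab}, it preserves type.
\end{proof}

\begin{example}
Let $\Phi=A_1$ and $m=1$, and use $x=\alpha_1$ as the coordinate. Then $\theta_v=x(x-1)\partial_x$, $\Theta=x-x^3$ and
\[
F^t_v=\tfrac12(x-1+t)\bigl((1-2t)x^2-(2-3t)\bigr).
\]
The region $0<x<1$ gives the zero $1-t$, which starts on the ceiling of the region and ends at the origin. The region $x>1$ gives the zero starting at $\sqrt2$, which ends in the free orbit $\{\pm1\}$. The values $t=\frac12$ and $t=\frac23$ show why the path must leave the real axis.
\end{example}

\subsection{Supports}\label{ss:supp}
It remains to adjust $\chi$ so that it preserves supports. We use a simple case of the involution principle \cite{GM}.

\begin{proof}[Proof of Theorem~\ref{regions}]
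For $K\subseteq[n]$, let $\chi_K:\cR^m(\Phi_K)\to\cN^m(\Phi_K)$ be the product of the maps $\chi$ for the irreducible components of $\Phi_K$. By Lemma~\ref{supp} and \eqref{ncK}, it is a bijection between the regions and the partitions with support contained in $K$. It preserves type, even up to conjugacy in $W_K$.

We define $\varphi$ on the regions with support $K$ by induction on $|K|$. Assume that, for every $K'\subsetneq K$, it is a type-preserving bijection between the regions and the partitions with support $K'$. Form a directed graph on $\cR^m(\Phi_K)\sqcup\cN^m(\Phi_K)$ with an arrow $R\to\chi_K(R)$ for every $R$, and an arrow $\nu\to\varphi^{-1}(\nu)$ whenever $\supp\nu\ne K$.

All in-degrees and out-degrees are at most one. The sources are the regions with support $K$, and the sinks are the partitions with support $K$. So the maximal paths match the sources bijectively with the sinks. Let $\varphi(R)$ be the end of the path starting at $R$. Every arrow preserves type, which completes the induction. The statement about separating walls now follows from Lemma~\ref{supp}.
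\end{proof}

\section{From facets to partitions in $\cN^m(\Phi)$}\label{s:fac}

We include a short derivation of Theorem~\ref{facets} from Theorem~\ref{stw}.

\begin{proof}[Proof of Theorem~\ref{facets}]
We may assume that $\Phi$ is irreducible. The map $\psi$ is bijective by Theorem~\ref{stw}, and preserves type by definition. Let $D$ be a facet, and put $J=D\cap[n]$ and $K=[n]\setminus J$.

The whole word $(r_1,r_2,\dots)$ has product $cw_\circ^m$, and the complement of $D$ has product $w_\circ^m$. Hence $\prod_{j\in D}\tau_j=c$, with the factors in order of position. The same argument for the first $n$ letters gives $\prod_{j\in J}\tau_j=cc_K^{-1}$. So the other $|K|$ reflections form a reduced factorization of $c_K$, and they lie in $W_K$. For $j\in J$, the word $u_jr_j$ has distinct letters, so $\tau_j$ has color $0$. It follows that $\delta_1\cdots\delta_m\in W_K$.

Thus $\psi$ sends the facets containing $-\alpha_i$ injectively into $\cN^m(\Phi_{[n]\setminus\{i\}})$. The link of $-\alpha_i$ is $\Delta^m(\Phi_{[n]\setminus\{i\}})$ by \cite[Theorem 3.7]{FR}; see \cite{Zhu} for a uniform treatment. By Theorem~\ref{stw} for this subsystem, the two sets have the same size. So the injection is onto.
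\end{proof}

\section{Conclusion}\label{s:con}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\omega=\varphi^{-1}\circ\psi$, and apply Theorems~\ref{regions} and~\ref{facets}.
\end{proof}

\subsection{Application}
Let $W$ be an irreducible finite real reflection group. A \emph{noncrossing parking function} is a pair $[u,\nu]$, with $\nu\in\cN^m(\Phi)$ and $u\in W$ taken modulo $W(\nu)$ on the right \cite{ARR,Rho1}. The group $W$ acts by left multiplication. A generator $g$ of $\mathbb Z/mh$ acts by
\[
g\,[u,(w_0,\dots,w_m)]=[ub^{-1},(bw_0b^{-1},b,w_1,\dots,w_{m-1})],\qquad b=cw_mc^{-1}.
\]
Let $g$ act on $V$ by the scalar $\lambda=\exp(-2\pi\ii/mh)$; the opposite convention is equivalent under complex conjugation.

The intermediate parking space conjecture of Armstrong, Reiner and Rhoades \cite{ARR}, extended to all $m$ in \cite{Rho1}, asks for an equivariant homogeneous system of parameters of degree $mh+1$ whose fixed locus is reduced and isomorphic to this $W\times\mathbb Z/mh$-set. It is known for the infinite families \cite{Rho2}, and a uniform computation of the $W$-action alone follows from \cite{DJV}. For $m=1$, even the weak form of the conjecture was left open in \cite{ARR} for $E_7$ and $E_8$.

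\begin{theorem}
For every irreducible finite real reflection group and every $m\ge1$, the map $\Theta^\circ$ is such a system of parameters. Its fixed locus $\cZ$ consists of $(mh+1)^n$ reduced points, and $[u,\nu(y)]\mapsto u\,x_y$ is a $W\times\mathbb Z/mh$-equivariant bijection onto $\cZ$.
\end{theorem}

\begin{proof}
By Theorems~\ref{bessis} and~\ref{zeros} and by \eqref{stab}, only the equivariance under $g$ remains to be shown. Let $y\in M_\Sigma$ and $y_s=f(\lambda^sx_y)$ for $0\le s\le1$. Multiplication by $\lambda^s$ carries the line $y-ze$ to the line $y_s-ze$, and multiplies $z$ by $\lambda^{sh}=\exp(-2\pi\ii s/m)$. So $y'=y_1$ lies in $M_\Sigma$. Write $\nu(y)=(w_0,\dots,w_m)$ and $\nu(y')=(w_0',\dots,w_m')$.

Let $\kappa$ be the clockwise arc of angle $2\pi/m$ that starts at $2$ and ends at $2\lambda^h$. The eigenvalues of $U_{y_s}$ stay in the closed unit disk, so $y_s-2e\in\Omega$ and the circle $|z|=2$ never meets the discriminant. Hence, for a path $\gamma$ starting at $2$, the lift of $\kappa\cdot(\lambda^h\gamma)$ for $y'$ ends at $\lambda$ times the endpoint of the lift of $\gamma$ for $y$.

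For $1\le j<m$ we have $\kappa\cdot(\lambda^h\rho_j)=\rho_{j+1}$, so $w'_{j+1}=w_j$. The path $\kappa\cdot(\lambda^h\rho_m)$ is a full clockwise turn followed by $\rho_1$. So $w_m=c^{-1}w_1'c$, that is, $w_1'=b$. The relation $w_0'\cdots w_m'=c$ then gives $w_0'=bw_0b^{-1}$. Finally, $\kappa\cdot(\lambda^h\rho_0)$ is homotopic to $\gamma_1^{-1}\cdot\rho_0$ through paths that end at $0$ and otherwise avoid $\Sigma$. Therefore $\lambda x_y=b^{-1}x_{y'}$, which is the required formula.
\end{proof}

\subsection{Question}
The map $\varphi$ is defined by following the zeros of \eqref{family} and then correcting supports. We do not know whether $\omega$ agrees with the bijection of \cite{FKT} in type $A_n$. Is there a direct combinatorial rule, stated in terms of Shi tableaux, for $\varphi$ or for another uniform bijection with the properties in Theorem~\ref{regions}?

\begin{thebibliography}{99}
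\bibitem{AT} T.~Abe and H.~Terao, \emph{Simple-root bases for Shi arrangements}, J. Algebra 422 (2015); arXiv:1111.3510.
\bibitem{Arm} D.~Armstrong, \emph{Generalized noncrossing partitions and combinatorics of Coxeter groups}, Mem. Amer. Math. Soc. 202 (2009).
\bibitem{ARR} D.~Armstrong, V.~Reiner and B.~Rhoades, \emph{Parking spaces}, Adv. Math. 269 (2015).
\bibitem{AST} D.~Armstrong, C.~Stump and H.~Thomas, \emph{A uniform bijection between nonnesting and noncrossing partitions}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{Ath04} C.~A.~Athanasiadis, \emph{Generalized Catalan numbers, Weyl groups and arrangements of hyperplanes}, Bull. London Math. Soc. 36 (2004).
\bibitem{Ath05} C.~A.~Athanasiadis, \emph{On a refinement of the generalized Catalan numbers for Weyl groups}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{Bes} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. 181 (2015).
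\bibitem{BW} T.~Brady and C.~Watt, \emph{A partial order on the orthogonal group}, Comm. Algebra 30 (2002).
\bibitem{BRT} A.~B.~Buan, I.~Reiten and H.~Thomas, \emph{From $m$-clusters to $m$-noncrossing partitions via exceptional sequences}, Math. Z. 271 (2012).
\bibitem{CD} G.~Chapuy and T.~Douvropoulos, \emph{Counting chains in the noncrossing partition lattice via the $W$-Laplacian}, J. Algebra 602 (2022).
\bibitem{Dou} T.~Douvropoulos, \emph{Parking space conjectures} and \emph{Research statement} (2022), unpublished notes on the author's web page.
\bibitem{DJV} T.~Douvropoulos and M.~Josuat-Verg\`es, \emph{Recursions and proofs in Cataland}, Proceedings of FPSAC 2023.
\bibitem{Dub} B.~Dubrovin, \emph{Differential geometry of the space of orbits of a Coxeter group}, Surv. Differ. Geom. 4 (1998).
\bibitem{FI} A.~Fink and B.~Iriarte Giraldo, \emph{Bijections between noncrossing and nonnesting partitions for classical reflection groups}, Port. Math. 67 (2010).
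\bibitem{FKT} S.~Fishel, M.~Kallipoliti and E.~Tzanaki, \emph{Facets of the $m$-generalized cluster complex and regions in the $m$-extended Catalan arrangement of type $A_n$}, arXiv:1302.2441.
\bibitem{FR} S.~Fomin and N.~Reading, \emph{Generalized cluster complexes and Coxeter combinatorics}, Int. Math. Res. Not. (2005).
\bibitem{FZ} S.~Fomin and A.~Zelevinsky, \emph{$Y$-systems and generalized associahedra}, Ann. of Math. 158 (2003).
\bibitem{GLTW} P.~Galashin, T.~Lam, M.-T.~Trinh and N.~Williams, \emph{Rational noncrossing Coxeter--Catalan combinatorics}, Proc. London Math. Soc. 129 (2024).
\bibitem{GM} A.~M.~Garsia and S.~C.~Milne, \emph{A Rogers--Ramanujan bijection}, J. Combin. Theory Ser. A 31 (1981).
\bibitem{KT} M.~Kallipoliti and E.~Tzanaki, \emph{Bijections between generalized Catalan families of types A and C}, arXiv:1610.03959.
\bibitem{Kim} J.~S.~Kim, \emph{New interpretations for noncrossing partitions of classical types}, arXiv:0910.2036.
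\bibitem{Lus} G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).
\bibitem{Mic} J.~Michel, \emph{Deligne--Lusztig theoretic derivation for Weyl groups of the number of reflection factorizations of a Coxeter element}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem{OT} P.~Orlik and H.~Terao, \emph{The number of critical points of a product of powers of linear functions}, Invent. Math. 120 (1995).
\bibitem{Rho1} B.~Rhoades, \emph{Parking structures: Fuss analogs}, J. Algebraic Combin. 40 (2014).
\bibitem{Rho2} B.~Rhoades, \emph{Evidence for parking conjectures}, J. Combin. Theory Ser. A 146 (2017).
\bibitem{Rip} V.~Ripoll, \emph{Lyashko--Looijenga morphisms and submaximal factorizations of a Coxeter element}, J. Algebraic Combin. 36 (2012); arXiv:1012.3825.
\bibitem{Sai} K.~Saito, \emph{On a linear structure of the quotient variety by a finite reflexion group}, Publ. Res. Inst. Math. Sci. 29 (1993).
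\bibitem{STW} C.~Stump, H.~Thomas and N.~Williams, \emph{Cataland: why the Fuss?}, arXiv:1503.00710.
\bibitem{Ter} H.~Terao, \emph{Multiderivations of Coxeter arrangements}, Invent. Math. 148 (2002).
\bibitem{Thi} M.~Thiel, \emph{On the $H$-triangle of generalised nonnesting partitions}, European J. Combin. 39 (2014).
\bibitem{Var} A.~Varchenko, \emph{Critical points of the product of powers of linear functions and families of bases of singular vectors}, Compositio Math. 97 (1995).
\bibitem{Yos} M.~Yoshinaga, \emph{Characterization of a free arrangement and conjecture of Edelman and Reiner}, Invent. Math. 157 (2004).
\bibitem{Zhu} B.~Zhu, \emph{Generalized cluster complexes via quiver representations}, J. Algebraic Combin. 27 (2008).
\end{thebibliography}

\end{document}
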